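\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}

\newcommand\bC{\mathbb C}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cZ{\mathcal Z}
\newcommand\rB{\mathrm B}
\newcommand\rH{\mathrm H}
\newcommand\SVec{\mathbf{SVec}}
\renewcommand\Vec{\mathbf{Vec}}
\newcommand\Rep{\mathbf{Rep}}
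\newcommand\Pic{\mathbf{Pic}}
\newcommand\Aut{\mathbf{Aut}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\SO{\mathrm{SO}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Mext{Mext}
\DeclareMathOperator\Fun{Fun}
\DeclareMathOperator\FPdim{FPdim}

\title{Minimal Nondegenerate Extensions and Twisted Spin Bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the categorical and the bordism classifications of invertible fermionic phases in $2+1$ dimensions agree. For every finite supergroup $(G,z)$, split or not, the group of minimal nondegenerate extensions of $\Rep(G,z)$ is dual to the bordism group of oriented 4-manifolds with a Spin-$G$ structure on the boundary. The isomorphism is a refined Reshetikhin--Turaev invariant. We also show that a pseudo-unitary braided fusion category with M\"uger center $\Rep(G,z)$ has a minimal nondegenerate extension if and only if a refined Crane--Yetter invariant equals $1$ on all closed Spin-$G$ 4-manifolds of signature zero.
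\end{abstract}

\maketitle

\section{Introduction}

There are two well known proposals for classifying invertible fermionic phases in $2+1$ dimensions with a finite symmetry. Such a symmetry is a \emph{supergroup} $(G,z)$, that is, a group with a central element $z$ of order two, the fermion parity. Gauging it produces a modular category that contains the category of charges $\Rep(G,z)$ and is as small as possible. Lan, Kong and Wen \cite{LKW} showed that these \emph{minimal nondegenerate extensions} form an abelian group $\Mext(\Rep(G,z))$, and proposed that this is the group of phases modulo the $E_8$ phase. The other proposal, due to Kapustin, Thorngren, Turzillo and Wang \cite{KTTW} and to Freed and Hopkins \cite{FH}, records a phase by its partition function on manifolds with structure group $\Spin\times_{\bZ_2}G$. We call these Spin-$G$ manifolds. For bosons the two approaches match, because $\Mext(\Rep(G))\cong\rH^3(G;\bC^\times)$ \cite{LKW}. For fermions, describing $\Mext(\Rep(G,z))$ is stated as an open problem in \cite{V}, and to our knowledge the agreement of the two proposals has not been proven.

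The purpose of this article is to prove it. Write $\Omega^G_n$ for the bordism group of Spin-$G$ $n$-manifolds, and $\Omega_4^{\SO,G}$ for the bordism group of compact oriented 4-manifolds with a Spin-$G$ structure on the boundary. The signatures of closed Spin-$G$ 4-manifolds form a subgroup $s(G)\bZ$, where $s(G)$ divides $16$, and there is an exact sequence
\begin{equation}\label{eq:ses}
0\to\bZ_{s(G)}\to\Omega_4^{\SO,G}\to\Omega_3^G\to0.
\end{equation}
To a minimal nondegenerate extension $\cM$ of $\Rep(G,z)$ we attach a character $Z_\cM$ of the middle group, given by the surgery formula \eqref{eq:Z}.

\begin{maintheorem}\label{thm:first}
For every finite supergroup $(G,z)$, the assignment $\cM\mapsto Z_\cM$ is an isomorphism of groups
$$\Mext(\Rep(G,z))\cong\Hom(\Omega_4^{\SO,G},\bC^\times).$$
\end{maintheorem}

\noindent The right hand side is the Freed--Hopkins group modulo the $E_8$ phase, see \S\ref{sub:bordism}.

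Our method also applies to M\"uger's question \cite{Mu} of which braided fusion categories have a minimal nondegenerate extension. Physically, the obstruction should be an anomaly, visible in a partition function on 4-manifolds. For a pseudo-unitary braided fusion category $\cA$ with M\"uger center $\Rep(G,z)$, formula \eqref{eq:alpha} defines a character $\alpha_\cA$ of $\Omega_4^G$. It is a finite sum read off from a Kirby diagram, and it involves nothing but $\cA$. We write $\sigma$ for the signature.

\begin{maintheorem}\label{thm:second}
Let $\cA$ be a pseudo-unitary braided fusion category with M\"uger center $\Rep(G,z)$, and let $\xi\in\bC^\times$. Then $\cA$ has a minimal nondegenerate extension of multiplicative central charge $\xi$ if and only if $\alpha_\cA(W)=\xi^{\sigma(W)}$ for all $W\in\Omega_4^G$. In particular, $\cA$ has a minimal nondegenerate extension if and only if $\alpha_\cA(W)=1$ whenever $\sigma(W)=0$.
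\end{maintheorem}

Earlier results on both problems are cohomological. Galindo and Venegas-Ram\'irez \cite{GV} reduced them to a sequence of obstructions using \cite{ENO2}, and Nikshych \cite{N} described $\Mext(\Rep(G,z))$ for abelian $G$. The closest work is that of Johnson-Freyd and Reutter \cite{JFR}. They proved existence for $G=\bZ_2$, which we use, and explained a complete obstruction theory in twisted supercohomology. Since supercohomology resembles the lowest layers of spin cobordism, their theory suggests our statements, but it does not identify its classes with manifold invariants. In the physics literature, cochain descriptions of the phases and their stacking were derived in \cite{ABK,BCHM}, the obstructions were compared with the layers of bordism in \cite{BuB}, and formulas for the anomaly of the same kind as \eqref{eq:alpha} were given in \cite{TKBB,YZ}. Recently, Kawasumi and Tachikawa \cite{KaT} matched grouplike super fusion categories with the cochain model for untwisted spin bordism in degree three. This parallels the case of Theorem \ref{thm:first} in which $G$ is split and the central charge is trivial. What we add is a proof that the manifold invariants are complete, for all supergroups and all central charges, together with the group law.

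Our first step resembles the strategy of D\'ecoppet and Yu \cite{DY}. They condense a symmetric algebra in a fusion 2-category until its fusion rules are grouplike, and then treat what remains by generalized cohomology, descending from fermions to bosons over $K(\bZ_2,2)$. In the same way, condensing the bosonic charges in $\cM$ leaves a category whose simple objects, up to the fermion, form the group $G$. Such categories are classified by lifts along a fibration over $K(\bZ_2,2)$. We do not compute the Postnikov invariants of this fibration. Instead, we define our invariants for all discrete groups, and use the Kan--Thurston theorem to assemble them into one cohomology class. It then suffices to test this class on three homotopy groups.

The article is organized as follows. In \S\ref{section:prelim} we review extensions and bordism. In \S\ref{section:invariants} we construct the invariants. In \S\ref{section:universal} we build the universal class and show that it controls the lifting problem. In \S\ref{section:computations} we deduce the main theorems and give examples.

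\section{Preliminaries on Extensions and Bordism}\label{section:prelim}

\subsection{Minimal Nondegenerate Extensions}\label{sub:mext}
We work over $\bC$. A fusion category is \emph{pseudo-unitary} if its global and Frobenius--Perron dimensions agree. It then has a unique spherical structure whose dimension function $d$ is $\FPdim$ (proposition 8.23 of \cite{ENO1}), and we always use this one. If $\cC$ is moreover nondegenerate braided, with twist $\theta$, its multiplicative central charge is $\xi(\cC)=\dim(\cC)^{-1/2}\sum_X\theta_Xd(X)^2$, where $X$ runs over the simple objects.

A \emph{minimal nondegenerate extension}, or \emph{minimal extension} for short, of a braided fusion category $\cA$ is a braided embedding into a nondegenerate braided fusion category in which the centralizer of $\cA$ is its M\"uger center $\cE$. Extensions are taken up to equivalence under $\cA$. By \cite{LKW} (see also \cite{N}), those of $\cE$ form an abelian group $\Mext(\cE)$. Its unit is the Drinfeld center $\cZ(\cE)$, and the product $\cM\odot\cM'$ is the category of local modules in $\cM\boxtimes\cM'$ over the canonical algebra of $\cE\boxtimes\cE$. The same formula makes the minimal extensions of $\cA$ a torsor over this group, if there are any, and central charges multiply. The central charge identifies $\Mext(\SVec)$ with the group of $16$-th roots of unity, and the primitive roots correspond to Ising categories.

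A braided fusion category $\cB$ is \emph{slightly degenerate} if its M\"uger center is $\SVec$. We write $f$ for the fermion, so that $d(f)=1$ and $\theta_f=-1$. By the main theorem and corollary 1.3 of \cite{JFR}, a pseudo-unitary slightly degenerate $\cB$ has a minimal extension, and every such extension is pseudo-unitary. So there are sixteen of them, and their central charges form a coset of the $16$-th roots of unity. Each is $\bZ_2$-graded by the monodromy with $f$, with trivial component $\cB$.

\subsection{Condensation and Crossed Extensions}\label{sub:crossed}
Fix a pseudo-unitary slightly degenerate $\cB$ and a minimal extension $\cC$. We write $\Aut$ for the categorical group of braided autoequivalences, and $\Pic(\cC)$ for the categorical 2-group of invertible $\cC$-module categories. The 1-truncation of $\Pic(\cC)$ is equivalent to $\Aut(\cC)$ \cite{ENO2}. Let $\Pic(\cC,f)$ consist of those modules whose autoequivalence fixes the class of $f$, and therefore preserves $\cB$. Restriction gives maps of pointed classifying spaces, which we take to be fibrations:
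\begin{equation}\label{eq:tower}
P:=\rB\Pic(\cC,f)\ \xrightarrow{\ p\ }\ S:=\rB\Aut(\cB)\ \longrightarrow\ K:=\rB\Aut(\SVec)=K(\bZ_2,2).
\end{equation}
The space $P$ is a 3-type. The group $\pi_1P$ is finite, $\pi_2P$ is the group of invertible objects of $\cC$, and $\pi_3P=\bC^\times$. Composition with the Hopf map $\eta$ sends an invertible object to its self-braiding.

Let $H$ be a discrete group. A pointed map $\rB H\to S$ is an action $\varphi$ of $H$ on $\cB$. Its composite with $S\to K$ classifies the central extension
\begin{equation}\label{eq:G}
G=\{g=(h,u_g)\ :\ h\in H,\ \ u_g:\varphi_h|_{\SVec}\to\id\ \text{a tensor isomorphism}\}
\end{equation}
of $H$ by $z=(1,-1)$. We let $G$ act through $H$.

A pointed map $\rB H\to P$ is a monoidal 2-functor $H\to\Pic(\cC,f)$. The direct sum of its values is a faithfully graded $H$-crossed braided category $\cD$ with neutral component $\cC$. We denote its crossed braiding by $c_{X,Y}:X\otimes Y\to\varphi_h(Y)\otimes X$, for $X$ of degree $h$. The action of $H$ on $\cB\subset\cD$ is classified by the composite with $p$. A pointed homotopy induces an equivalence of extensions of $\cC$, which realizes the corresponding isomorphism of actions. This construction commutes with pullback and does not require $H$ to be finite. For finite $H$, it produces every crossed extension of $\cC$ whose action fixes $f$. See theorem 7.12 of \cite{ENO2} and section 8 of \cite{DN}.

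Now let $\cA$ be pseudo-unitary with M\"uger center $\Rep(G,z)$, and put $H=G/\langle z\rangle$. Condensing the algebra $\Fun(H)$ of $\Rep(H)$, that is, de-equivariantizing, gives a pseudo-unitary slightly degenerate $\cB$ with an action $a:\rB H\to S$. We have $\cA=\cB^H$, and \eqref{eq:G} recovers $G$. Condensation is an equivalence between braided fusion categories containing $\Rep(H)$ and $H$-crossed braided fusion categories $\cD$. The category $\cD^H$ is nondegenerate exactly when the grading is faithful and the neutral component is nondegenerate, and their central charges then agree (theorem 4.44, proposition 4.56 and theorem 6.16 of \cite{DGNO}). Counting dimensions gives the following reformulation, which is essentially that of \cite{GV}.

\begin{proposition}\label{prop:lifts}
A pointed lift $\ell:\rB H\to P$ of $a$ determines a minimal extension $\cD^H$ of $\cA$ with central charge $\xi(\cC)$. It depends only on the class of $\ell$ up to homotopy through pointed lifts. As $\cC$ runs over the sixteen minimal extensions of $\cB$, every minimal extension of $\cA$ arises in this way.
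\end{proposition}

\subsection{Twisted Spin Bordism}\label{sub:bordism}
For a space $X$ with a map $w:X\to K$, let $\Omega_n(X)$ be the bordism group of closed oriented $n$-manifolds $N\to X$ equipped with a homotopy from $w|_N$ to $w_2(N)$. This is a homology theory on spaces over $K$. Its coefficients in degrees $0$ to $4$ are $\Omega^{\Spin}_n=\bZ,\bZ_2,\bZ_2,0,\bZ$, and the last group is generated by the K3 surface, of signature $-16$. We write $\Omega_n(X,X')$ for the relative group of any map $X'\to X$. We have $\Omega_n(K)=\Omega^{\SO}_n$. If $\rB H\to K$ classifies $G$, then
$$\Omega_n(\rB H)=\Omega_n^G,\qquad\Omega_4(K,\rB H)=\Omega_4^{\SO,G}.$$
The sequence \eqref{eq:ses} follows from $\Omega_4^{\SO}=\bZ$ and $\Omega_3^{\SO}=0$.

The groups $I^n(X)=\Hom(\Omega_n(X),\bC^\times)$ form a cohomology theory on spaces over $K$. It is represented by a parametrized spectrum \cite{MS}, namely the fibrewise Brown--Comenetz dual of the Thom spectrum.

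\begin{rem}
For finite $G$, the group of \cite{FH} is the Anderson dual group $(I_\bZ\Omega^G)^4$. The $E_8$ phase is the image of a generator of $(I_\bZ\Omega^{\SO})^4=\bZ$. The groups $\Omega_n(K,\rB H)$ are finite and $(I_\bZ\Omega^{\SO})^5=0$. So the long exact sequence of the pair identifies the quotient by the $E_8$ phase with $\Hom(\Omega_4^{\SO,G},\bC^\times)$.
\end{rem}

On a connected oriented manifold of dimension at least three, a Spin-$G$ structure is a homomorphism from the fundamental group of the frame bundle to $G$ that sends a full rotation to $z$, up to conjugation. On the complement of a framed link $L\subset S^3$, the spin structure of $S^3$ turns this into a homomorphism $\rho:\pi_1(S^3\smallsetminus L)\to G$. Consider a component with meridian $\mu$, framing $n$ and framed longitude $\lambda$. The structure extends over the surgery torus if and only if $\rho(\lambda)=z^n$. It extends over the component and over a 2-handle attached along it if and only if in addition $\rho(\mu)=1$. For $G=\bZ_2$, this is the usual description of spin structures by characteristic sublinks.

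Finally, a map of connected spaces is \emph{acyclic} if its homotopy fibre has the integral homology of a point. Acyclic maps are stable under composition and homotopy pullback. They are surjective on $\pi_1$, and they induce isomorphisms on $\Omega_*$ by the Atiyah--Hirzebruch spectral sequence. The Kan--Thurston theorem \cite{KT} states that every pointed connected space $X$ receives an acyclic map $\rB\Gamma\to X$ with $\Gamma$ a discrete group.

\section{Invariants of Crossed Extensions}\label{section:invariants}

In this section, $H$ is any discrete group, $\cD$ is the extension given by a pointed map $\rB H\to P$, and $G$ is as in \eqref{eq:G}. We put $\xi=\xi(\cC)$ and $\delta=(\dim(\cB)/2)^{1/2}$. The construction combines Turaev's surgery invariants \cite{T,TV} with the spin refinement of \cite{KM,Bl} and the Kirby diagram form of the Crane--Yetter invariant in \cite{BaB}.

\subsection{Kirby Colours}

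\begin{lemma}\label{lem:ribbon}
The category $\cD$ is rigid, and it has a unique spherical structure for which $d(X)=\FPdim(X\otimes X^*)^{1/2}$ on simple objects. This makes $\cD$ a ribbon $H$-crossed category.
\end{lemma}
\begin{proof}
Free profinite groups have cohomological dimension one. Hence a cohomology class of a finite group in degree at least two, with coefficients in a finite module or in $\bC^\times$, vanishes after inflation to a larger finite group. Applying this to the two Postnikov invariants of $P$, we find a finite group $H_0$ and a map $\rB H_0\to P$ that is onto on $\pi_1$. The corresponding extension $\cD^0$ is a fusion category. It is pseudo-unitary, since both of its dimensions equal $|H_0|\dim(\cC)$.

Given $h,k\in H$, pull $\cD$ back to the free group on two letters mapping to $h$ and $k$. The result is also a pullback of $\cD^0$, because a pointed map out of a wedge of circles is determined by its effect on $\pi_1$. Thus objects of degree $h$ have duals. Moreover, the isomorphisms $X\to X^{**}$ of trace $d(X)$, for $X$ simple, are compatible with the tensor product of degrees $h$ and $k$. They therefore form a pivotal structure. It is spherical because $d(X)=d(X^*)$, and the action preserves it by uniqueness.

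It remains to compare the left and right twists $\theta^l,\theta^r:X\to\varphi_h(X)$ of a simple object of degree $h$. Choose an isomorphism $v:\varphi_h(X)\to X$. By sphericity and naturality of $c$, the traces of $v\theta^l$ and $v\theta^r$ are given by the same figure eight diagram. Hence $\theta^l=\theta^r$.
\end{proof}

Let $X$ be simple of degree $h$. As $f\otimes X$ is simple, we have
\begin{equation}\label{eq:grading}
c_{X,f}\circ c_{f,X}=u^{-1}\otimes\id_X
\end{equation}
for a unique isomorphism $u:\varphi_h(f)\to f$. One hexagon axiom shows that $(h,u)$ belongs to $G$. The other shows that this element is multiplicative in $X$. We obtain a faithful grading $\cD=\bigoplus_{g\in G}\cD_g$, with $\cD_1=\cB$ and $\cD_1\oplus\cD_z=\cC$. The crossed braiding gives $\varphi_k(\cD_g)=\cD_{kgk^{-1}}$. Define the Kirby colours
$$\omega_g=\frac1{2\delta}\sum_{X\in\mathrm{Irr}(\cD_g)}d(X)\,X.$$
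Frobenius reciprocity gives $X\omega_g=d(X)\omega_{kg}$ for $X\in\cD_k$. In particular, $d(\omega_g)=d(\omega_1)=\delta$. Further, $\omega_g$ is the only combination of objects of $\cD_g$ of dimension $\delta$ on which every $X\in\cB$ acts by $d(X)$.

\subsection{Diagrams}

A \emph{descent datum} for $\cD$ consists of a surjection $H\to H'$, an action of $H'$ on $\cB$, and an isomorphism between its pullback and the action of $H$ on $\cB$. Write $R$ for the kernel of the surjection. The datum provides tensor isomorphisms $t_r:\varphi_r|_\cB\to\id$ for $r\in R$, which are compatible with products and with conjugation by $H$. It also provides a surjection of supergroups $G\to G'$, whose kernel is identified with $R$ through $r\mapsto(r,t_r|_{\SVec})$. We now fix a descent datum.

\begin{definition}
A diagram is a framed link $L\subset S^3$ with a homomorphism $\rho:\pi_1(S^3\smallsetminus L)\to G$, such that each component has at least one of the following two types:
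\begin{enumerate}
\item[a.] It is \emph{surgical} if $\rho(\lambda)=z^n$.
\item[b.] It is \emph{neutral} if $\rho(\mu)=1$ and $\rho(\lambda)=rz^n$ for some $r\in R$.
\end{enumerate}
\end{definition}

We evaluate a diagram with Turaev's functor on $H$-coloured ribbon graphs (chapter VI of \cite{T}, and \cite{TV}). Colour each component by $\omega_{\rho(\mu)}$. In going once around the component, the colour is acted upon by $\rho(\lambda)$. For a surgical component this action is trivial. For a neutral one, we close the strand with the coupon $t_r$. The two rules agree on a component of both types. We denote the resulting number by $\langle L\rangle$. It does not depend on the choices of meridians, orientations or positions of coupons, because $\varphi_k(\omega_g)=\omega_{kgk^{-1}}$, $\omega_g^*=\omega_{g^{-1}}$, and $t$ is natural and compatible with conjugation. Let $\sigma(L)$ and $b(L)$ be the signature and the nullity of the linking matrix, and put
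$$[L]=\xi^{-\sigma(L)}\,\delta^{-b(L)}\,\langle L\rangle.$$

\begin{lemma}\label{lem:kirby}
Let $L=L'\cup L''$ be a diagram with $L'$ surgical and $L''$ neutral. Then $[L]$ depends only on the Spin-$G$ manifold obtained by surgery on $L'$ and on the framed link $L''$ inside it. It is also unchanged by handle slides within $L''$. If $L$ is surgical and presents a connected sum of copies of $S^1\times S^2$, then $[L]=1$.
\end{lemma}
\begin{proof}
Suppose that a strand coloured by $X\in\cD_g$ has been slid over a component coloured by $\omega_k$. For each simple $Y\in\cD_k$, expand the identity of $X\otimes Y$ over the simple objects $V\in\cD_{gk}$, and carry one of the two resulting vertices along the parallel strands. That vertex is acted upon by the longitude. If the component is surgical, this does nothing. If both strands are neutral, the action is undone by the coupons, since $t_r$ is natural and monoidal. We are left with a circle coloured by $V$ and interrupted by a short edge $Y$. The sum over $Y$ and the vertices, with weights $d(Y)$, is $d(V)$ times the identity of $X^*\otimes V$. This gives the diagram before the slide, with colour $\omega_{gk}$. The change of colour is exactly the change in $\rho(\mu)$. So $[L]$ is invariant under slides over surgical components, and under slides of one neutral component over another.

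A split surgical unknot of framing $\pm1$ has $\rho(\mu)=z$. The Gauss sums of $\cB$ vanish because $\theta_{f\otimes X}=-\theta_X$ for $X\in\cB$, and $\dim(\cC)=4\delta^2$. So this unknot evaluates to $\xi^{\pm1}$, and $[L]$ is invariant under blow-ups. By Kirby's theorem \cite{Ki}, every orientation preserving diffeomorphism between surgered manifolds is realized by blow-ups, blow-downs and slides. An isotopy of $L''$ in the surgered manifold is realized by slides over $L'$. This proves the first two claims. For the last one, we may assume that $L$ is a $0$-framed unlink. Each of its components evaluates to $d(\omega_g)=\delta$.
\end{proof}

For $X\in\cB$ and $g\in G$, let $\kappa_g:X\to\varphi_g(X)$ be $\delta u_g^{-1}$ on the largest summand of $X$ that lies in $\SVec$, and zero on the remaining simple summands.

\begin{lemma}\label{lem:killing}
A $0$-framed circle coloured by $\omega_g$ around a strand $X\in\cB$ evaluates to $\kappa_g$.
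\end{lemma}
\begin{proof}
By naturality we may take $X$ simple. Let $e:X\to\varphi_g(X)$ be the evaluation. Sliding a strand $Y\in\cB$ over the circle gives $(e\otimes\id_Y)\,c_{Y,X}c_{X,Y}=e\otimes\id_Y$. If $e\neq0$, then $e$ is invertible, so $X$ lies in the M\"uger center $\SVec$. In that case \eqref{eq:grading} gives $e=d(\omega_g)u_g^{-1}$.
\end{proof}

\subsection{The Relative Invariant}

A class in $\Omega_4(\rB H',\rB H)$ is represented by a Spin-$G'$ manifold $W$ with a lift of its structure to $G$ along the boundary. We use representatives for which $W$ and $Y=-\partial W$ are connected and nonempty. The sum is then given by boundary connected sum.

Build $W$ from $Y\times[0,1]$ with handles of index $1$, $2$, $3$ and a single 4-handle. As $G\to G'$ is onto, we may extend the lift over the 1-handles. Let $L_0$ be a surgery link for $Y$. Let $L_1$ be a $0$-framed unlink, split from $L_0$, with one component for each 1-handle. Let $L_2$ be the attaching link of the 2-handles. By \S\ref{sub:bordism}, the link $L=L_0\cup L_1\cup L_2$ is a diagram in which $L_0\cup L_1$ is surgical and $L_2$ is neutral. Note that $b(L)$ is the number of 3-handles.

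\begin{theorem}\label{thm:U}
The formula $U(W)=[L]$ defines a character of $\Omega_4(\rB H',\rB H)$. It is invariant under equivalence, and natural under pullback, of the extension $\cD$ together with its descent datum.
\end{theorem}
\begin{proof}
We first vary the lift over a 1-handle. This replaces the holonomy $g$ around a component of $L_1$ by $gr$, with $r\in R$. The disc spanning that component meets only $L_2$, so lemma \ref{lem:killing} replaces the component with a coupon. The coupons $\kappa_{gr}$ and $\kappa_g$ differ by $\varphi_g(t_r)$. As $t_r$ is monoidal, this isomorphism splits into one factor on each strand. Move these factors along $L_2$ to the closing coupons. Since $t$ is compatible with products and conjugation, they convert the closing coupons for one lift into those for the other. Thus $[L]$ is unchanged.

Next, any two handle decompositions as above are related by isotopies, slides, and births and deaths of pairs of index $1,2$ or $2,3$ (see \cite{Ki} and section 4.2 of \cite{GS}). Moves of the 1-handles and the choice of $L_0$ only change the presentation of the 3-manifold containing $L_2$. These and the moves of 2-handles are covered by lemma \ref{lem:kirby}. Moves of 3-handles do not affect $L$. At a birth of index $1,2$, choose the lift that extends over the cancelling pair. Both new components are then surgical, and lemma \ref{lem:kirby} applies again. A birth of index $2,3$ adds a split $0$-framed unknot, which multiplies $\langle L\rangle$ by $\delta$ and raises $b(L)$ by one. Hence $U(W)$ is well defined.

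A bordism of $W$ relative to its boundary can be made connected. It is then a sequence of surgeries on $0$-spheres and circles, and of their inverses. The first kind is connected sum with $S^1\times S^3$, which adds a split $0$-framed unknot and so preserves $[L]$. For the second kind, choose a decomposition in which the circle is the core of a summand $S^1\times D^3$ formed by a 1-handle. Surgery turns the corresponding component of $L_1$ into a $0$-framed 2-handle. The structure extends over the surgery, so the meridian of this component has trivial holonomy in $G'$, and we lift it to $1\in G$. The same diagram then describes both manifolds.

Finally, let $V$ be a connected Spin-$G$ bordism from $Y$ to $Y'$, and let $-\partial W'=Y'$. We claim that $U(V\cup W')=U(W')$. If $V$ consists of 1-handles and 2-handles, the same diagram computes both sides, as the components coming from $V$ are surgical. In general, write $V=V_1\cup\overline V_2$, where $V_1$ and $V_2$ are of this form and the bar denotes the reversed bordism. The double $V_2\cup\overline V_2$ is bordant to a cylinder relative to its boundary, so
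$$U(V\cup W')=U(\overline V_2\cup W')=U(V_2\cup\overline V_2\cup W')=U(W').$$
Thus $U$ is an invariant of relative bordism. It is multiplicative and $U(D^4)=1$, so it is a character. The last assertion is clear from the formula.
\end{proof}

\subsection{Two Special Cases}

\subsubsection{Closed Manifolds}
Let $\cA=\cB^H$ be as in \S\ref{sub:crossed}, and let $W$ be a closed connected Spin-$G$ 4-manifold. Choose a Kirby diagram for $W$, with $n_3$ handles of index three. The structure assigns an element $g_i\in G$ to the meridian of the $i$-th dotted circle. Replace that circle with the coupon $\kappa_{g_i}$, and colour every 2-handle by $\omega_1$. The word read along a 2-handle is trivial in $H$, so the structure isomorphisms of the action close the strand. This gives a ribbon graph $T_W$ coloured in $\cB$, and we put
\begin{equation}\label{eq:alpha}
\alpha_\cA(W)=\delta^{-n_3}\,\langle T_W\rangle_\cB.
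\end{equation}

To see that this is well defined, choose a free group $\Lambda$ surjecting onto $H$. The map $p$ is onto on $\pi_1$ (lemma \ref{lem:fibre} below), so $\rB\Lambda\to S$ lifts to $P$. This yields a $\Lambda$-crossed extension with a descent datum along $\Lambda\to H$. Apply theorem \ref{thm:U} to $W$ with a ball removed, taking $L_0$ empty. Then $\sigma(L)=\sigma(W)$, and lemma \ref{lem:killing} gives
\begin{equation}\label{eq:Uclosed}
U(W)=\xi(\cC)^{-\sigma(W)}\,\alpha_\cA(W).
\end{equation}
So $\alpha_\cA$ is a character of $\Omega_4^G$. By \eqref{eq:alpha}, it does not depend on $\cC$.

\subsubsection{The Grouplike Case}
Now let $\cB=\SVec$, so that $\delta=1$ and $S=K$, and let $H$ be any discrete group. Let $W$ be an oriented 4-manifold with a Spin-$G$ structure on its connected boundary. Choose a surgical diagram $L_0$ for $Y=-\partial W$, and let $W_0$ be its trace. We put
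\begin{equation}\label{eq:Z}
Z_\cD(W)=\xi^{-\sigma(W_0\cup_YW)}\,\langle L_0\rangle.
\end{equation}
When $H$ is finite and $\cM=\cD^H$, we also denote this number by $Z_\cM$.

\begin{proposition}\label{prop:Z}
Formula \eqref{eq:Z} defines a character of $\Omega_4(K,\rB H)$, which is natural under pullback. For any descent datum, its pullback to $\Omega_4(\rB H',\rB H)$ is $U$. For finite $H$, we have $Z_{\cM\odot\cM'}=Z_\cM Z_{\cM'}$.
\end{proposition}
\begin{proof}
We claim that deleting a neutral component does not change $\langle L\rangle$. Its colour is $(1+f)/2$. Using \eqref{eq:grading}, unlink the strand $f$ from the other components. The isomorphisms $u$ that appear compose to the one attached to $\rho(\lambda)=rz^n$, so together with the closing coupon they give $(-1)^n$. Crossing changes of $f$ with itself have no effect and preserve the parity of the framing. The remaining knot therefore gives $\theta_f^n=(-1)^n$. The signs cancel, which proves the claim.

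By the proof of lemma \ref{lem:kirby}, $Z_\cD(W)$ is independent of $L_0$. It is invariant under bordism relative to the boundary because the signature is. Moving a Spin-$G$ handle of index one or two across $Y$ adds to $L_0$ a split $0$-framed unknot or a neutral component. Neither factor of \eqref{eq:Z} changes. As in theorem \ref{thm:U}, it follows that $Z_\cD$ is a character. In the definition of $U$, the claim gives $\langle L\rangle=\langle L_0\rangle$, and $\sigma(L)=\sigma(W_0\cup_YW)$. Hence $U=Z_\cD$.

For the last assertion, put $\cE=\Rep(G,z)$ and $\widehat G=(G\times G)/\langle(z,z)\rangle$, and embed $H$ in $\widehat G$ diagonally. The canonical algebra is $\Fun(\widehat G/H)$, inside the Tannakian subcategory $\Rep(\widehat G)$ of $\cE\boxtimes\cE$. So the crossed extension $\cD''$ attached to $\cM\odot\cM'$ is obtained by condensing $\Fun(\widehat G)$ in $\cM\boxtimes\cM'$ and keeping the degrees in $H$. Condensing $\Fun(H\times H)$ first, we find that $\cD''$ is the category of modules over $1\oplus(f\boxtimes f)$ in $\bigoplus_{g\in G}\cD_g\boxtimes\cD'_g$. The free module functor is a ribbon $H$-crossed functor that preserves the $G$-grading. By the characterization of Kirby colours, it sends $\omega_g\boxtimes\omega'_g$ to $\omega''_g$. Thus $\langle L_0\rangle$ is multiplicative, and so is $\xi$.
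\end{proof}

\section{The Universal Class}\label{section:universal}

We return to a general pair $\cB\subset\cC$, and write $F$ for the fibre of $p:P\to S$.

\subsection{The Fibre}
Lifts of autoequivalences from $\cB$ to $\cC$ are studied in detail by Luo and Tian \cite{LT}. We only need the following.

\begin{lemma}\label{lem:fibre}
The space $F$ is a connected 3-type, with $|\pi_1F|\leq2$, $\pi_2F=\{1,f\}$, and $\pi_3F=\bC^\times$. Further, $f\circ\eta=-1$.
\end{lemma}
\begin{proof}
Composing $\cB\subset\cC$ with an autoequivalence of $\cB$ gives a minimal extension with the same central charge, hence an equivalent one. So every autoequivalence of $\cB$ extends to $\cC$, and $F$ is connected. As $S$ is a 2-type, $\pi_3F=\pi_3P$, and $\pi_2F$ consists of the invertible objects of $\cC$ that centralize $\cB$. These are $1$ and $f$, and the self-braiding of $f$ is $-1$.

An element of $\pi_1F$ is a braided autoequivalence $\Phi$ of $\cC$ with a tensor trivialization on $\cB$. Write $\cC=\cB\oplus\cC_z$. The $\cB$-bimodule $\cC_z$ is invertible, so the left module functor $\Phi|_{\cC_z}$ is isomorphic to $-\otimes x$ for a unique invertible object $x$ of $\cB$. Since $\Phi$ preserves the monodromy between $\cB$ and $\cC_z$, the object $x$ centralizes $\cB$. This defines a homomorphism $\pi_1F\to\{1,f\}$.

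Suppose that $x=1$. We may then assume that $\Phi$ is the identity functor, with trivial tensor structure on $\cB\times\cC$. As $\Phi$ is braided, the tensor structure is also trivial on $\cC\times\cB$. On $\cC_z\times\cC_z$ it is an automorphism of the bimodule equivalence $\cC_z\boxtimes_\cB\cC_z\to\cB$, that is, a scalar. Rescaling on $\cC_z$ by a square root removes it. So the homomorphism is injective.
\end{proof}

\subsection{Construction of the Class}
A \emph{model} is a surjection of discrete groups $\Lambda\to\Lambda'$, together with a pointed map $\rB\Lambda'\to S$ and a pointed lift $\rB\Lambda\to P$ of the composite. A model determines a crossed extension with a descent datum, and hence a character $U$.

\begin{proposition}\label{prop:universal}
There is a class $u\in I^4(S,P)$ whose pullback to every model is $U$. If $\cB=\SVec$, its pullback to $I^4(K,\rB H)$ along any pointed map $\rB H\to P$ is $Z_\cD$.
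\end{proposition}
\begin{proof}
All fibre products below are homotopy fibre products of pointed spaces. Choose acyclic maps $\rB\Gamma'\to S$ and $\rB\Gamma\to P\times_S\rB\Gamma'$. As $F$ is connected, $\Gamma\to\Gamma'$ is onto, so this is a model. The map $\Omega_4(\rB\Gamma',\rB\Gamma)\to\Omega_4(S,P)$ is an isomorphism. We let $u$ correspond to the character $U$ of this model.

Let $\Lambda\to\Lambda'$ be another model. Put $S_1=\rB\Gamma'\times_S\rB\Lambda'$ and $P_1=\rB\Gamma\times_P\rB\Lambda$. These spaces are acyclic over $\rB\Lambda'$ and $\rB\Lambda$ respectively. The fibre of $P_1\to S_1$ is $\rB R_\Gamma\times_F\rB R_\Lambda$, where $R_\Gamma$ and $R_\Lambda$ are the two kernels. It is connected, because $\rB R_\Gamma\to F$ is a pullback of $\rB\Gamma\to P\times_S\rB\Gamma'$ and so is acyclic. We may therefore repeat the first construction with $P_1\to S_1$ in place of $P\to S$. This gives a model $\Theta\to\Theta'$ which maps to both of the previous ones, and for which $\Omega_4(\rB\Theta',\rB\Theta)\to\Omega_4(\rB\Lambda',\rB\Lambda)$ is an isomorphism. By the naturality in theorem \ref{thm:U}, the class $u$ and the character $U$ of $\Lambda\to\Lambda'$ have the same pullback to this model. Hence they agree on $\Omega_4(\rB\Lambda',\rB\Lambda)$.

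If $\cB=\SVec$, proposition \ref{prop:Z} shows that the second assertion holds for $\rB\Gamma\to P$. For a general $H$, choose an acyclic map $\rB\Theta\to\rB\Gamma\times_P\rB H$ and use the naturality of $Z$ in the same way.
\end{proof}

Let $\beta\in I^4(S)$ be the image of $u$. Represent $\beta$ by a section of the fibration over $S$ that represents $I^4$, and let $Q\to S$ be the space of fibrewise paths from $\beta$ to the zero section. A lift of a map $a:X\to S$ to $Q$ is then a nullhomotopy of $a^*\beta$. A representative of $u$ provides a nullhomotopy of $p^*\beta$, that is, a map $q:P\to Q$ over $S$.

\subsection{The Lifting Problem}

\begin{theorem}\label{thm:lifting}
Let $H$ be a finite group and $a:\rB H\to S$ a map. Then $q$ induces a bijection between homotopy classes of lifts of $a$ to $P$ and homotopy classes of nullhomotopies of $a^*\beta$.
\end{theorem}
\begin{proof}
Use the image of the base point to identify the fibre of $Q$ with the infinite loop space $F'$ that represents the untwisted theory $I^3$. We have $\pi_jF'=\Hom(\Omega^{\Spin}_{3-j},\bC^\times)$. So $F'$ is a connected 3-type with homotopy groups $\bZ_2$, $\bZ_2$, $\bC^\times$. Up to sign, the map $q:F\to F'$ classifies the character of $\Omega_3^{\Spin}(F)$ that sends $Y\to F$ to $u(W)$, for any spin manifold $W$ with $-\partial W=Y$. A pointed map $\rB\Lambda\to F$ is a model with $\Lambda'=1$, so proposition \ref{prop:universal} computes this character by diagrams. We will use the following observation. If the colours of a diagram are equivariant objects, and the closing coupons are their equivariant structures, then the crossed evaluation is the ordinary evaluation in the equivariantization.

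\emph{Degree three.} Let $e:\bC^\times\to\bC^\times$ be the map induced by $q$ on $\pi_3$. A generator $\gamma$ of $\rH^3(\bZ_n;\bC^\times)$ gives a map $\rB\bZ_n\to K(\bC^\times,3)\to F$, whose extension is $\cC\boxtimes\Vec^\gamma_{\bZ_n}$. Let $Y$ be surgery on the $n$-framed unknot, with any spin structure and with holonomy $1\in\bZ_n$ around the meridian. Its class in $\Omega_3^{\Spin}(F)$ is the image of the $n$-th root of unity $\langle\gamma,[Y]\rangle\in\pi_3F$.

The invariant $U(W)$ is a product of two factors. The factor coming from $\cC$ is $1$, by the last claim of lemma \ref{lem:kirby}. The other factor is $\theta_X^n$, where $X$ is a simple object of degree $1$ in $\cZ(\Vec^\gamma_{\bZ_n})$. The twists of these objects are $\exp(2\pi i(k/n^2+j/n))$, where $k$ is prime to $n$ and determined by $\gamma$. So $U(W)$ is a primitive $n$-th root of unity. It follows that $e$ is bijective on the $n$-th roots of unity for every $n$. As $\bC^\times$ is divisible, the kernel and the cokernel of $e$ are uniquely divisible.

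\emph{Degree two.} We have $q(f)\circ\eta=e(f\circ\eta)=e(-1)\neq1$. So $q$ is bijective on $\pi_2$.

\emph{Degree one.} Let $\cI$ be the Ising category whose noninvertible simple object $\varsigma$ has twist $\exp(2\pi i/16)$. By \S\ref{sub:mext}, we can write $\cC=\cC'\odot\cI$ for a minimal extension $\cC'$ of $\cB$. Condensing $1\oplus(f\boxtimes f)$ in $\cC'\boxtimes\cI$ gives a $\bZ_2$-crossed extension $\cD$ of $\cC$. The subcategory $\cB\subset\cD$ consists of the free modules on $\cB\boxtimes1$. These are canonically equivariant, so the action on $\cB$ is trivialized, and we obtain a map $\rB\bZ_2\to F$. Let $r$ be the generator of $R$. By \eqref{eq:grading}, the component $\cD_r$ is generated by the free modules on $\cB\boxtimes\varsigma$. Hence $\omega_r$ is the image of $\omega_1\boxtimes\varsigma/\sqrt2$.

Let $L_0$ be the $2$-framed unknot with $\rho(\mu)=r$, so that $Y=\mathbb{RP}^3$. Let $W$ be the reverse of its trace, so that $L_2$ is a $0$-framed meridian. Evaluate this diagram in $\cC'\boxtimes\cI$. The factor coming from $\cC'$ is $1$ by lemma \ref{lem:kirby}. The factor coming from $\cI$ is $\theta_\varsigma^2=\exp(2\pi i/8)$. Thus the class of $\rB\bZ_2\to F\to F'$ has order at least $8$. If $q$ were trivial on $\pi_1$, this class would come from the universal cover of $F'$. But the group of homotopy classes of maps from $\rB\bZ_2$ to that cover has order at most $|\rH^2(\bZ_2;\bZ_2)|\cdot|\rH^3(\bZ_2;\bC^\times)|=4$. So $q$ is onto on $\pi_1$, and it is bijective by lemma \ref{lem:fibre}.

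We conclude that the homotopy fibre of $q:P\to Q$ is a simply connected 3-type whose homotopy groups are rational vector spaces. The cohomology of a finite group with coefficients in a rational representation vanishes in positive degrees. By obstruction theory, every map $\rB H\to Q$ lifts to $P$, uniquely up to homotopy.
\end{proof}

\section{Existence and Classification}\label{section:computations}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm:second}]
Write $\cA=\cB^H$, with action $a:\rB H\to S$, and let $\cC$ be any minimal extension of $\cB$. By proposition \ref{prop:universal} and \eqref{eq:Uclosed}, we have
$$a^*\beta=\xi(\cC)^{-\sigma}\,\alpha_\cA.$$
As $F$ is connected, every lift of $a$ is homotopic to a pointed one. By proposition \ref{prop:lifts} and theorem \ref{thm:lifting}, $\cA$ therefore has a minimal extension of central charge $\xi(\cC)$ if and only if $\alpha_\cA=\xi(\cC)^\sigma$. Every minimal extension of $\cA$ has central charge $\xi(\cC)$ for some $\cC$, which proves that the condition is necessary.

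Conversely, suppose that $\alpha_\cA=\xi^\sigma$. The K3 surface with the constant map lifts to $P$, so $\beta$ is trivial on it. Thus $\xi^{16}=\xi(\cC)^{16}$. Consequently $\xi$ is the central charge of one of the sixteen minimal extensions of $\cB$, and the previous paragraph applies to that extension. Finally, a character that is trivial on the kernel of $\sigma$ factors through $s(G)\bZ$, so it has the form $\xi^\sigma$.
\end{proof}

\begin{rem}
Pseudo-unitarity supplies the spherical structures used in \S\ref{section:invariants}, and we make no claim about Theorem \ref{thm:second} without it. It holds for all unitary and all weakly integral fusion categories. In particular, it is no restriction in Theorem \ref{thm:first}.
\end{rem}

\subsection{Classification}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Put $\cE=\Rep(G,z)$. Here $\cB=\SVec$ and $S=K$, and the action is the map $w:\rB H\to K$ that classifies $G$. By proposition \ref{prop:Z}, $\cM\mapsto Z_\cM$ is a homomorphism.

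Fix $\cC\in\Mext(\SVec)$. By \eqref{eq:Z} and proposition \ref{prop:universal}, $\beta$ is the character $\xi(\cC)^{-\sigma}$ of $\Omega_4^{\SO}$. Since $I^3(K)=0$, homotopy classes of nullhomotopies of $w^*\beta$ correspond bijectively to classes in $I^4(K,\rB H)$ with image $\beta$. Theorem \ref{thm:lifting} and proposition \ref{prop:universal} now give a bijection
\begin{equation}\label{eq:bijection}
\pi_0\{\text{lifts of }w\text{ to }P\}\ \cong\ \{\chi\in\Hom(\Omega_4^{\SO,G},\bC^\times):\chi(\mathbb{CP}^2)=\xi(\cC)^{-1}\},
\end{equation}
which sends a pointed lift to the invariant $Z_\cM$ of its minimal extension. By \eqref{eq:ses}, every character takes $\mathbb{CP}^2$ to a $16$-th root of unity. Letting $\cC$ vary, we see that the homomorphism is surjective.

Suppose now that $Z_\cM=1$. Then $\xi(\cM)=1$, so $\cC$ is the toric code $\cZ(\SVec)$, with simple objects $1,e,m,f$. By \eqref{eq:bijection}, all pointed lifts that give $\cM$ or the unit $\cZ(\cE)$ lie in a single free homotopy class. The pointed classes within a free class form an orbit of $\pi_1F$, so there are at most two. It is enough to show that each of them gives $\cZ(\cE)$.

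If $G$ is split, a splitting identifies lifts with maps $\rB H\to F$. The constant map gives $\cZ(\SVec)\boxtimes\cZ(\Rep(H))=\cZ(\cE)$, and it is fixed by $\pi_1F$. So it is the only pointed class.

If $G$ is not split, then $w\neq0$ in $\rH^2(H;\bZ_2)$. The category $\cZ(\cE)=\cZ(\Rep(G))$ contains both $\cE$ and the Tannakian category $\Rep(G)$, and they share the subcategory $\Rep(H)$. After condensation, they become $H$-stable subcategories of $\cC$, generated by $f$ and by a boson, say $e$. So $H$ fixes every simple object of the pointed category $\cC$. Its action is then given by a class in $\rH^2(H;\Hom(\{1,e,m,f\},\bZ_2))$. This class takes the value $w$ on $e$ and on $f$, and hence the value $0$ on $m$. Now change the identification of the neutral component with $\cC$ by the autoequivalence that exchanges $e$ and $m$. This changes the class, so it gives a different pointed class of lifts, but it does not change the minimal extension. Thus both pointed classes give $\cZ(\cE)$.
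\end{proof}

\subsection{Examples}
Combining Theorem \ref{thm:first} with \eqref{eq:ses} determines the order of the group, and the central charges that occur.

\begin{corollary}\label{cor:order}
The group $\Mext(\Rep(G,z))$ has order $s(G)\cdot|\Omega_3^G|$. The central charges of its elements are exactly the $s(G)$-th roots of unity. The extensions of central charge $1$ form a subgroup isomorphic to $\Hom(\Omega_3^G,\bC^\times)$.
\end{corollary}

\begin{example}
If $G=H\times\langle z\rangle$, the map $\rB H\to K$ factors through a point, and \eqref{eq:ses} splits. For every finite group $H$, we find
$$\Mext(\Rep(H)\boxtimes\SVec)\cong\bZ_{16}\times\Hom(\Omega_3^{\Spin}(\rB H),\bC^\times).$$
For $H=\bZ_2$, this recovers the known group $\bZ_{16}\times\bZ_8$ \cite{N}.
\end{example}

For finite $G$, the kernel of the signature is the torsion subgroup of $\Omega_4^G$. So if $\Omega_4^G$ is torsion free, the condition of Theorem \ref{thm:second} always holds.

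\begin{corollary}
If $G$ is cyclic, every pseudo-unitary braided fusion category with M\"uger center $\Rep(G,z)$ has a minimal nondegenerate extension.
\end{corollary}
\begin{proof}
We have $\rH_4(H;\bZ)=0$. By the Atiyah--Hirzebruch spectral sequence, the quotient of $\Omega_4^G$ by the K3 surface is built from subquotients of $\rH_3(H;\bZ_2)$ and $\rH_2(H;\bZ_2)$. If $|H|$ is odd, both vanish. Otherwise $w$ generates $\rH^2(H;\bZ_2)$. The differential $\rH_3(H;\bZ_2)\to\rH_1(H;\bZ_2)$ is dual to $x\mapsto\mathrm{Sq}^2x+wx=wx$ \cite{Te}, so it is bijective, and the quotient has order at most $2$.

Every braided autoequivalence of an Ising category is isomorphic to the identity, and every tensor automorphism of the identity is trivial on $f$. So an action on an Ising category has $w=0$. By corollary \ref{cor:order}, it follows that $s(G)<16$. The quotient is therefore detected by the signature modulo $16$, and $\sigma$ is injective on $\Omega_4^G$.
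\end{proof}

\end{document}
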